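\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathfrak M}
\newcommand{\m}{\mathfrak m}
\newcommand{\B}{\mathcal B}
\newcommand{\Hs}{\mathcal H}
\newcommand{\yy}{\mathbf y}
\newcommand{\cc}{\mathbf c}
\newcommand{\Rae}{\R_{\mathrm{an},\exp}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Real}{Re}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Solutions asymptotic to transseries]{Solutions of analytic differential equations asymptotic to transseries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

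\begin{abstract}
We prove that the field of logarithmic-exponential transseries is isomorphic to a Hardy field of analytic germs, by an isomorphism that commutes with the derivation, the exponential and all restricted analytic functions. Hence every transseries solution of a system of differential equations and inequalities definable in $\Rae$ is the asymptotic expansion of a non-oscillating solution. For analytic vector fields, this answers a question of Le Gal and Sanz S\'anchez.
\end{abstract}

\maketitle

\section{Introduction}

In this paper, we show that the formal solutions of real analytic differential equations come from actual solutions, even if they involve real exponents, logarithms and exponentials. The model is a theorem of L\'opez-Hernanz, Rib\'on, Sanz S\'anchez and Vivas \cite{LRSV}, which provides orbits of a biholomorphism asymptotic to a formal invariant curve. Le Gal and Sanz S\'anchez \cite{LS} proved its counterpart for real vector fields, extending work of Bonckaert \cite{Bon}: a formal invariant curve that is not contained in the singular locus is the expansion of a trajectory, which can be chosen non-oscillating if the field is analytic. They ask, in the introduction of \cite{LS}, for an extension to series with real exponents and to general transseries. We solve this problem for analytic vector fields, and we do so for all equations simultaneously.

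Let us fix the terms of the statement. We denote by $\Rae$ the real field equipped with the exponential and with the restrictions of analytic functions to compact cubes. Its definable sets include all bounded subanalytic sets. We denote by $\T$ the ordered differential field of logarithmic-exponential transseries in a variable $x>\R$. It is an elementary extension of $\Rae$ \cite{DMM97}, so the condition $f\in S$ makes sense for $f\in\T^d$ and a definable set $S\subset\R^d$. A curve $y(t)$ is \emph{non-oscillating} if, for each such $S$, either $y(t)\in S$ for all large $t$ or $y(t)\notin S$ for all large $t$. A \emph{Hardy field} is a field of germs at $+\infty$ of real functions that is closed under differentiation.

\begin{Theorem}\label{th:main}
There exists an injective morphism of $\R$-algebras $\iota$ from $\T$ to the ring of germs at $t=+\infty$ of real analytic functions such that:
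\begin{enumerate}[(i)]
\item $\iota x=t$ and $\iota(f')=(\iota f)'$ for every $f\in\T$;
\item if $S\subset\R^d$ is definable in $\Rae$ and $f\in\T^d$ belongs to $S$, then $(\iota f)(t)\in S$ for all large $t$.
\end{enumerate}
\end{Theorem}

By (ii), $\iota$ preserves the order and commutes with $\exp$, $\log$ and restricted analytic functions. On finite exp-log expressions it is therefore the substitution $x=t$. Moreover, if $g$ is a truncation of $f$ and $c\m$ is the first omitted term, then $\iota f-\iota g\sim c\,\iota\m$. In this sense $\iota f$ is \emph{asymptotic} to $f$. For a series $\sum_{k\ge0}c_kx^{-\alpha_k}$ with increasing real exponents, this implies that $\iota f$ has $f$ as asymptotic expansion in the usual sense.

\begin{Corollary}\label{cor:systems}
Let $S$ be definable in $\Rae$ and let $f\in\T^d$ satisfy the condition $(x,f,f',\dots,f^{(k)})\in S$. Then there is a non-oscillating analytic curve $y$, asymptotic to $f$, with $(t,y(t),\dots,y^{(k)}(t))\in S$ for all large $t$.

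In particular, let $\xi$ be an analytic vector field at $0\in\R^d$ and let $\Gamma\in\T^d$ be infinitesimal, with $\xi(\Gamma)\neq0$ and $\xi(\Gamma)\in\T\,\Gamma'$. Then $\xi$ has a non-oscillating trajectory with a parametrization asymptotic to $\Gamma$.
\end{Corollary}

No rank or non-resonance condition is required. For ordinary power series we obtain a Borel theorem that respects all analytic differential relations.

\begin{Corollary}\label{cor:borel}
The Taylor map $C^\infty(\R,0)\to\R[[s]]$ has a section that is a morphism of $\R$-algebras and commutes with $d/ds$ and with substitution in convergent power series.
\end{Corollary}

The closest earlier results concern algebraic equations. Van der Hoeven \cite{Hoe} realized the differentially algebraic transseries as a Hardy field. Aschenbrenner and van den Dries \cite{AD}, relying on the theory of maximal Hardy fields \cite{ADH24}, realized the whole of $\T$ as a Hardy field of analytic germs. These are isomorphisms of ordered differential fields, so they transfer differential polynomial relations but do not apply to a general analytic equation. Compatibility with analytic functions was known for the germs definable in $\Rae$ \cite{DMM97}, and extensions by integrals and exponentials in this setting were studied by Kaplan \cite{Kap2}. Summation methods \cite{Eca,RS,Cos} give distinguished solutions for particular classes of series. Our map $\iota$ is not canonical, and we do not claim that it commutes with composition. Nor do we treat vector fields that are only $C^\infty$, or the converse problem of expanding a given trajectory.

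\medskip

The proof follows the scheme of \cite{LRSV}. There, one translates by a long truncation of the formal curve, puts the linear part in Ramis--Sibuya form, and separates the variables into nodes and saddles. An integral operator then produces orbits with high contact, and high contact is shown to imply infinite contact. Our main task is to make this scheme available when neither the equation nor the scale of the expansion is known in advance.

We extend $\iota$ one element $z$ at a time. Section~\ref{sec:prelim} contains the preliminaries and Section~\ref{sec:linear} the linear theory, where a factorization theorem of Aschenbrenner, van den Dries and van der Hoeven replaces Turrittin's theorem. In Section~\ref{sec:reduction} we look at the first derivative of $z$ that depends, up to flat terms, on the previous ones. A Cauchy inequality for definable functions shows that the resulting equation is automatically close to a linear one with coefficients of moderate size. We solve this equation formally in Section~\ref{sec:formal} and analytically in Section~\ref{sec:existence}. The two solutions satisfy the same definable conditions, and Section~\ref{sec:end} concludes from this.

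The alternative between transcendental and algebraic approximations goes back to Kaplansky and is the framework of \cite{Hoe,ADH17,ADH24}. Linear approximation of definable differential equations appears in \cite{Kap1}. The use of transcendence to exclude oscillation appears, for formal curves, in \cite{RSS,LS}.

\section{Definable functions, transseries and realizations}\label{sec:prelim}

In an ordered field containing $\R$, we write $\phi\preceq\psi$ if $|\phi|\le C|\psi|$ for some real $C$, and $\phi\prec\psi$ if $\psi\ne0$ and $\phi/\psi$ is infinitesimal. We write $\phi\asymp\psi$ if $\phi\preceq\psi\preceq\phi$, and $\phi\sim\psi$ if $\phi-\psi\prec\psi$. A \emph{class} is an equivalence class of non-zero elements for $\asymp$. These symbols are applied to vectors and matrices through their norms.

\subsection{Definable functions}
From now on, \emph{definable} refers to the real field $\mathcal R$ equipped with the restricted analytic functions and the real power functions. This structure is o-minimal, polynomially bounded and has analytic cell decomposition, and its definable functions are piecewise given by terms \cite{Mil}. A subfield $K\supset\R$ of $\T$ that is closed under restricted analytic functions and real powers is thus an elementary substructure. We say \emph{$K$-definable} when parameters from $K$ are allowed, and we denote by $K\langle p\rangle$ the smallest such subfield containing $K$ and the family $p$.

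We use the preparation theorem \cite[Theorem 2.1]{DS}. It says that the domain of a definable function $\phi(b,s)$, where $s$ is a single variable, is covered by finitely many definable sets on each of which
\[
\phi(b,s)=\alpha(b)\,|s-\vartheta(b)|^q\,u(b,s),\qquad \tfrac12<u<2,
\]
with $q\in\R$ and $\alpha,\vartheta,u$ definable. In particular, if the class of $s>0$ does not meet $K$, then each class of $K\langle s\rangle$ contains an element $\alpha s^q$ with $\alpha\in K$.

\begin{lemma}\label{lem:cauchy}
For every $K$-definable map $\phi:K^r\to K^d$ there exist a non-empty, closed, nowhere dense, $K$-definable set $Z$ and a real $C$ such that, outside $Z$, the map $\phi$ is $C^1$ and
\[
|D\phi(p)|\le C\,|\phi(p)|/\dist(p,Z).
\]
\end{lemma}

\begin{proof}
It suffices to treat one component $\phi$ and one partial derivative $\partial_s\phi$. Let $Z$ contain the boundaries of the sets given by the preparation theorem and the graphs of the functions $\vartheta$. Enlarge $Z$ so that, outside it, $\phi$ is $C^2$ and the signs of $\partial_s\phi$ and $\partial_s^2\phi$ are locally constant. Consider the segment through $p$ in the direction of $s$, with center $p$ and length $\dist(p,Z)$. On this segment $|\phi|\le C_1|\phi(p)|$ for a real constant $C_1$, and $|\partial_s\phi|$ is monotone. Apply the mean value theorem to the half of the segment where $|\partial_s\phi|\ge|\partial_s\phi(p)|$.
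\end{proof}

\subsection{Transseries}
We refer to \cite{DMM01} and \cite[Appendix A]{ADH17} for the construction of $\T$. Set $\ell_0=x$ and $\ell_{n+1}=\log\ell_n$. Define real vector spaces $V_n$, groups of monomials $\M_n$ and fields $L_n$ by
\[
V_0=\R\ell_1,\qquad \M_n=\exp V_n,\qquad L_n=\R[[\M_n]],\qquad V_{n+1}=L_n^{\succ}+\R\ell_{n+1}+\R\ell_{n+2}.
\]
Here $\R[[\M_n]]$ is the field of series with reverse well-ordered support in $\M_n$, and $L_n^\succ$ consists of the series all of whose monomials are infinite. Put $L_{-1}=\R$.

The fields $L_n$ increase. Each of them has bounded exponential height and logarithmic depth, and their union is $\T$. They are closed under definable functions and under the derivation, which acts term by term. The definition gives:
\begin{enumerate}[(T1)]
\item every infinitesimal of $L_n$ is $\preceq\ell_n^{-\beta}$ for some real $\beta>0$;
\item $\m'/\m\in L_{n-1}+\R\,\ell_{n+1}'$ for every $\m\in\M_n$.
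\end{enumerate}
We also need the following fact (see \cite{AD}):
\begin{enumerate}[(T1)]\setcounter{enumi}{2}
\item $L_n$ contains no strictly monotone sequence of length $\omega_1$.
\end{enumerate}
Indeed, suppose that $\M_n$ contains none and that $(f_\alpha)_{\alpha<\omega_1}$ increases in $L_n$. The leading monomial of $f_\beta-f_\alpha$ stabilizes, first in $\beta$ and then in $\alpha$. Its coefficients then yield an uncountable increasing sequence in $\R$, which is absurd. The property passes from $L_n$ to $\M_{n+1}$ by taking logarithms.

Until the end of Section~\ref{sec:existence} we fix $n$ and write
\[
L=L_n,\qquad \tau=\ell_{n+1},\qquad \delta\phi=\phi'/\tau',\qquad \phi^\dagger=\delta\phi/\phi .
\]
Thus $\delta$ is the derivative with respect to $\tau$, it preserves $L$, and infinitesimals of $L$ are $\preceq e^{-\beta\tau}$ for some $\beta>0$. We use the same notation for germs, with $\tau=\log_{n+1}t$. The following standard rules hold in $\T$ and in Hardy fields containing $\tau$:
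\begin{gather}
\phi\preceq1\ \Rightarrow\ \delta\phi\prec1,\label{eq:small}\\
0<\phi\prec\psi\ \Rightarrow\ \phi^\dagger<\psi^\dagger,\qquad\quad 0\ne\phi\preceq\psi\prec1\ \Rightarrow\ \psi^\dagger\preceq\phi^\dagger.\label{eq:dagger}
\end{gather}
If $m\ge1$, rule \eqref{eq:small} applied to $1/m$ and to $\phi/m^k$ gives
\begin{equation}\label{eq:growth}
\phi\preceq m^k\ \Rightarrow\ \delta\phi\prec m^{k+1}.
\end{equation}
Rules \eqref{eq:small} and \eqref{eq:growth} remain valid for complex $\phi$.

\subsection{Realizations}

\begin{definition}
A subfield $K$ of $\T$ is \emph{admissible} if it contains $\R(x)$ and is closed under definable functions and under the derivation. A \emph{realization} of $K$ is a map $\iota$ on $K$ that satisfies the conditions of Theorem~\ref{th:main}, with $\mathcal R$ in place of $\Rae$.
\end{definition}

Given a realization, we identify $K$ with the Hardy field $\iota K$. A $K$-definable set or function then becomes a set or function depending on $t$. A first-order statement with parameters in $K$ holds in $K$ if and only if it holds in $\mathcal R$ for all large $t$. By cell decomposition, a $K$-definable function of $p$ is analytic in $(t,p)$ outside a nowhere dense $K$-definable set. We enlarge the set $Z$ of Lemma~\ref{lem:cauchy} so that it contains this one.

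\begin{lemma}\label{lem:extension}
Let $\iota$ be a realization of $K$. Let $p=(p_j)$ be a family in $\T$ and $\tilde p=(\tilde p_j)$ a family of analytic germs. Assume that:
\begin{enumerate}[(a)]
\item every $K$-definable condition satisfied by $p$ is satisfied by $\tilde p(t)$ for large $t$;
\item there are $K$-definable functions $F_j$ with $p_j'=F_j(p)$ and $\tilde p_j'=F_j(\tilde p)$.
\end{enumerate}
Then $K\langle p\rangle$ is admissible and $\iota$ extends to a realization of it with $\iota p=\tilde p$.
\end{lemma}

\begin{proof}
By (a), the map $\phi(p)\mapsto\phi(\tilde p)$, where $\phi$ is $K$-definable, is well defined and preserves definable conditions. Each element of $K\langle p\rangle$ is obtained from $K$ and $p$ by field operations, powers and restricted analytic functions. These operations preserve analyticity, and they obey the same chain rule in $\T$ and for germs. The lemma follows from (b) by induction on the number of operations.
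\end{proof}

\section{Linear differential operators}\label{sec:linear}

For an operator $A=\sum a_j\delta^j$ we put $\|A\|=\max|a_j|$. We denote by $A\phi$ the composition of $A$ with multiplication by $\phi$, and by $A(\phi)$ the value of $A$ at $\phi$. Thus $A(\phi)$ is the constant coefficient of $A\phi$. We borrow two results from the theory of algebraic differential equations.

\begin{theorem}[Aschenbrenner, van den Dries, van der Hoeven]\label{th:adh}\
\begin{enumerate}[(i)]
\item Let $H$ be $\T$ or a maximal Hardy field. Every monic linear differential operator over $H$ is a product of monic operators of order one over $H[i]$.
\item For every non-zero $A\in L[\delta]$ and every $\epsilon\in L^\times$ there is $\phi\in L^\times$ such that $\|A\phi\|\asymp\epsilon$.
\end{enumerate}
\end{theorem}

Part (i) holds in every real closed, $\omega$-free, newtonian $H$-field \cite[\S14.5]{ADH17}. The field $\T$ has these properties by \cite[Chapter 15]{ADH17}, and maximal Hardy fields have them by the main theorem of \cite{ADH24}. The statement is not affected by replacing the derivation with a multiple of it. Part (ii) is the linear case of the Equalizer Theorem \cite[Theorem 6.0.1]{ADH17}, which applies because of \eqref{eq:small}.

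\begin{lemma}\label{lem:linear}
Let $A=(\delta-\lambda_r)\cdots(\delta-\lambda_1)$ with $\lambda_j\in H[i]$, where $H$ is as above.
\begin{enumerate}[(i)]
\item We have $\lambda_j\preceq\|A\|$ for all $j$.
\item If $A\in L[\delta]$, then $\phi\mapsto\|A\phi\|$ induces an increasing bijection of the set of classes of $L$, and $\|A\phi\|\succeq\phi$. Moreover $A(\phi)\asymp\|A\phi\|$, except for $\phi$ in at most $r$ classes of $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\phi>0$ define $\phi_1=\phi$ and $\phi_{j+1}=\phi_j\,(1+|\phi_j^\dagger-\lambda_j|)$. Then
\[
(\delta-\lambda_j)\phi_j=\phi_{j+1}B_j,\qquad B_j=\frac{\delta+\phi_j^\dagger-\lambda_j}{1+|\phi_j^\dagger-\lambda_j|},
\]
so $A\phi=\phi_{r+1}B_r\cdots B_1$ with $\|B_j\|\asymp1$. By \eqref{eq:small}, reduction modulo infinitesimals is a ring morphism from the operators with bounded coefficients to the integral domain $\C[\delta]$. Hence $\|A\phi\|\asymp\phi_{r+1}\ge\phi$. Furthermore, $A(\phi)\prec\|A\phi\|$ if and only if $\phi_j^\dagger-\lambda_j\prec1$ for some $j$.

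To prove (i), take $\phi=1$. Then $1\le\phi_j\preceq\|A\|$, and $\phi_j^\dagger\prec\phi_j$ by \eqref{eq:growth}. Therefore $|\lambda_j|\le\phi_{j+1}+|\phi_j^\dagger|\preceq\|A\|$.

To prove (ii), let $\phi,\psi\in L$ be positive and put $u_j=\phi_j/\psi_j$. We have
\[
u_{j+1}\le u_j(1+|u_j^\dagger|)=u_j+|\delta u_j|.
\]
By \eqref{eq:small}, a bound $u_1\preceq e^{-\beta\tau}$ with $\beta\ge0$ is thus inherited by every $u_j$. Together with (T1), this shows that the map on classes is well defined and strictly increasing. It is onto by Theorem~\ref{th:adh}(ii). Finally, if $\phi\prec\psi$ then $\phi_j^\dagger-\psi_j^\dagger=u_j^\dagger\succeq1$ by \eqref{eq:dagger}. So, for each $j$, the condition $\phi_j^\dagger-\lambda_j\prec1$ can hold in only one class.
\end{proof}

\section{Reduction to an almost linear equation}\label{sec:reduction}

Consider an admissible field $K$, endowed with a realization, such that
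\[
L_{n-1}\cup\M_n\subset K\subsetneq L,
\]
and fix $z\in L\setminus K$. The accuracies to which $z$ can be approximated in $K$ form the set
\[
W=\{\rho\in K:\ \rho>0\text{ and }z-a\preceq\rho\text{ for some }a\in K\}.
\]
It has no smallest class, since we can always add to $a$ the leading term of $z-a$. By (T3), there are monomials $\rho_1\succ\rho_2\succ\cdots$ in $W$ such that each element of $W$ exceeds some $\rho_k$.

\begin{definition}
An element of $L$, or a germ, is \emph{flat} if it is $O(\rho)$ for every $\rho\in W$. An element $m\ge1$ of $K$ is \emph{moderate} if $\rho/m\in W$ for every $\rho\in W$.
\end{definition}

Powers of a moderate element are moderate, and multiplication by a moderate element preserves flatness. No difference $z-a$ with $a\in K$ is flat.

\subsection{Choice of the derivation}
The operator $\delta$ need not preserve flatness, so we twist it.

\begin{lemma}\label{lem:twist}
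There exists $\kappa\in K$ such that $\nabla=\delta-\kappa$ has the following property: for each $\varrho\in W$ there is $\rho\in W$ such that $\nabla\phi\prec\varrho$ whenever $\phi\in L$ and $\phi\preceq\rho$.
\end{lemma}

\begin{proof}
Let $N_k$ be the set of $\phi\in L$ with $\phi\preceq(\rho_l/\rho_k)^\dagger$ for some $l>k$. By \eqref{eq:dagger} and (T1), the $N_k$ are convex subgroups that contain $\R$, and the cosets $\rho_k^\dagger+N_k$ decrease. By (T2), there is $b_k\in L_{n-1}$ with $\rho_k^\dagger+N_k=b_k/\tau'+N_k$.

Consider the part of the series $b_k$ formed by its monomials outside $\tau'N_k$. These parts are truncations of one another, so they are all truncations of their union $b\in L_{n-1}$. Then $\kappa=b/\tau'$ lies in $K$ and in all the cosets.

Given $k$, choose $l>k$ with $\rho_k^\dagger-\kappa\preceq(\rho_l/\rho_k)^\dagger$. Then also $\rho_l^\dagger-\kappa\preceq(\rho_l/\rho_k)^\dagger$, and hence
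\[
\nabla\rho_l=\rho_l(\rho_l^\dagger-\kappa)\preceq\rho_k\,\delta(\rho_l/\rho_k)\prec\rho_k .
\]
For bounded $u$ we obtain $\nabla(\rho_lu)=u\nabla\rho_l+\rho_l\,\delta u\prec\rho_k$.
\end{proof}

We write $J^ry=(y,\nabla y,\dots,\nabla^{r-1}y)$. By Lemma~\ref{lem:twist}, $J^rw$ is flat for every flat $w\in L$. Also, for all $r$ and $\varrho\in W$ there is $a\in K$ with $J^r(z-a)\prec\varrho$.

\subsection{Generic jets}

\begin{definition}
A \emph{deep ball} is a closed ball in $K^r$ with radius $\varrho\in W$ and with center $p$ such that $p-J^rz\prec\varrho$. We say that $J^rz$ is \emph{generic} if its distance to every non-empty, nowhere dense, $K$-definable subset of $L^r$ is not flat.
\end{definition}

There are deep balls of every radius in $W$, and the intersection of two deep balls contains a third. We also regard a deep ball as a ball in $L^r$, and as a ball in $\R^r$ that depends on $t$. Notice that $J^1z=z$ is generic.

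\begin{lemma}\label{lem:generic}
Assume that $J^rz$ is generic.
\begin{enumerate}[(i)]
\item Every $K$-definable subset of $K^r$ contains a deep ball or is disjoint from one.
\item For every $K$-definable map $\phi$ on $K^r$ there exist $\varrho\in W$ and a deep ball on which $\phi$ is analytic, $|D\phi|\le|\phi|/\varrho$ and $\max|\phi|\le2\min|\phi|$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $Z$ is nowhere dense and $K$-definable, then $\dist(J^rz,Z)\succ\varrho$ for some $\varrho\in W$. A deep ball of radius $\prec\varrho$ then lies at distance $\succ\varrho$ from $Z$. For (i), let $Z$ be the boundary of the set. For (ii), let $Z$ be given by Lemma~\ref{lem:cauchy}; the last inequality follows from the mean value theorem.
\end{proof}

If some jet of $z$ is not generic, we obtain the following normal form.

\begin{proposition}\label{pro:reduction}
Assume that $J^rz$ is generic and $J^{r+1}z$ is not. Then there exist a deep ball $\B\subset K^r$, a $K$-definable function $Y$ analytic on $\B$, a moderate element $m$, a vector $\cc=(c_0,\dots,c_{r-1})\in K^r$ and a positive $\eta\in K$ such that:
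\begin{enumerate}[(i)]
\item $\nabla^rz-Y(J^rz)$ is flat;
\item $\cc\preceq m$, $\ \eta m^r\prec1$, and $|DY-\cc|\le\eta$ on $\B$.
\end{enumerate}
\end{proposition}

\begin{proof}
Some nowhere dense $K$-definable set $Z$ has a point $(p,q)\in L^r\times L$ such that $p-J^rz$ and $q-\nabla^rz$ are flat. Outside the preimage of a nowhere dense subset of $K^r$, the set $Z$ is a finite union of graphs. Since $p$ belongs to every deep ball and $J^rz$ is generic, we get $q=Y(p)$ for a $K$-definable function $Y$. By Lemma~\ref{lem:generic} applied to $Y$ and $DY$, there are $m\in K$, $\varrho\in W$ and a deep ball on which $Y$ is analytic,
\[
m/2\le 1+|DY|\le m\qquad\text{and}\qquad |D^2Y|\le m/\varrho .
\]

We claim that $m$ is moderate. Given $\rho\in W$, choose $b\in K$ with $\nabla^rz-b\prec\rho$, so that $Y(p)-b\prec\rho$. Lemma~\ref{lem:generic}, now applied to $Y-b$, provides $\tilde\rho\in W$ such that
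\[
|DY(p)|\le|Y(p)-b|/\tilde\rho\le\rho/\tilde\rho .
\]
Hence $\rho/m\succeq\min(\rho,\tilde\rho)$, which proves the claim.

It follows that $Y(J^rz)-Y(p)$ is flat, and this gives (i). It also follows that there is $\varrho_0\in W$ with $m^{r+1}\varrho_0\prec\varrho$. We take for $\B$ a deep ball contained in the previous one, of radius at most $\varrho_0$. Then (ii) holds with $\cc$ the value of $DY$ at the center of $\B$ and $\eta=m\varrho_0/\varrho$.
\end{proof}

In the situation of Proposition~\ref{pro:reduction}, we put
\[
P(y)=\nabla^ry-Y(J^ry),\qquad A=\nabla^r-\sum_{j<r}c_j\nabla^j .
\]
Let $y$ and $y+w$ be two elements of $L$, or two germs, whose jets $J^r$ lie in $\B$. By the mean value theorem,
\begin{equation}\label{eq:mean}
P(y+w)-P(y)=A(w)-E\cdot J^rw,\qquad |E|\le\eta .
\end{equation}

\section{Existence of a formal solution}\label{sec:formal}

The equation $P(y)=0$ may have no solution in $L$, because solving it may require the new logarithm $\tau$. We remove this obstruction by changing the constant term.

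\begin{proposition}\label{pro:formal}
There exist flat elements $w\in L$ and $\gamma\in K$ such that $P(z+w)=\gamma$.
\end{proposition}

\begin{proof}
Let us first check that
\begin{equation}\label{eq:dominant}
\eta\,|J^r\phi|\prec\|A\phi\|\qquad\text{for all }\phi\in L^\times .
\end{equation}
Put $g=\phi^\dagger-\kappa$. Then $\nabla^j\phi=g_j\phi$, where $g_0=1$ and $g_{j+1}=gg_j+\delta g_j$. If $g\preceq m$, then $g_j\preceq m^j$ by \eqref{eq:growth}, so $\eta|J^r\phi|\prec\phi\preceq\|A\phi\|$. If $g\succ m$, then $g_j\sim g^j$ by \eqref{eq:growth}, so $A(\phi)\sim g^r\phi\succ J^r\phi$. This proves \eqref{eq:dominant}.

We construct flat elements $w_\alpha\in L$ and $\gamma_\alpha\in K$ by transfinite induction, starting from $w_0=\gamma_0=0$. The errors $\epsilon_\alpha=P(z+w_\alpha)-\gamma_\alpha$ will be strictly decreasing for $\prec$. They are flat because $\epsilon_0$ is.

Suppose that $\epsilon_\alpha\ne0$. By Lemma~\ref{lem:linear} there is a unique $\m_\alpha\in\M_n$ with $\|A\m_\alpha\|\asymp\epsilon_\alpha$, and it is flat since $\m_\alpha\preceq\epsilon_\alpha$. We distinguish two cases.
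\begin{itemize}
\item If $A(\m_\alpha)\asymp\epsilon_\alpha$, we add to $w_\alpha$ the real multiple $c\,\m_\alpha$ such that $A(c\,\m_\alpha)\sim-\epsilon_\alpha$. By \eqref{eq:mean} and \eqref{eq:dominant}, the error decreases.
\item Otherwise, we add the leading term of $\epsilon_\alpha$ to $\gamma_\alpha$. This term belongs to $K$, and the error again decreases.
\end{itemize}
The monomials $\m_\alpha$ decrease strictly, so the second case occurs at most $r$ times by Lemma~\ref{lem:linear}.

At a limit ordinal $\lambda$, let $\gamma_\lambda$ be the eventual value of $\gamma_\alpha$. Let $w_\lambda\in L$ be the sum of all the terms added to $w_0$ so far. We have $w_\lambda-w_\alpha\preceq\m_\alpha$. Hence \eqref{eq:mean} and \eqref{eq:dominant} give $\epsilon_\lambda-\epsilon_\alpha\preceq\|A\m_\alpha\|\asymp\epsilon_\alpha$ for all large $\alpha<\lambda$. So $\epsilon_\lambda\prec\epsilon_\alpha$ for all $\alpha<\lambda$.

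The classes of $L$ form a set, so the construction stops at some $\alpha$ with $\epsilon_\alpha=0$.
\end{proof}

We now replace $z$ by $z+w$ and $Y$ by $Y+\gamma$. This changes neither $W$ nor the deep balls, and Proposition~\ref{pro:reduction} remains valid. We still have $z\notin K$, and now $P(z)=0$.

\section{Existence of asymptotic solutions}\label{sec:existence}

The aim of this section is to find an analytic counterpart of the formal solution $z$. By a \emph{solution in} a deep ball $\B'\subset\B$ we mean a germ $y$ with $P(y)=0$ and $J^ry(t)\in\B'$ for all large $t$. Such a germ is analytic, since it solves an analytic equation.

\begin{theorem}\label{th:existence}
There exists a germ $\tilde z$ that is a solution in every deep ball contained in $\B$.
\end{theorem}

\subsection*{Choice of coordinates}
Let $H$ be a maximal Hardy field containing $K$. The substitution $\delta\mapsto\nabla$ is an automorphism of $H[i][\delta]$. By Theorem~\ref{th:adh} and Lemma~\ref{lem:linear}(i), we can therefore write
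\[
A=(\nabla-\mu_r)\cdots(\nabla-\mu_1),\qquad \mu_j\in H[i],\quad \mu_j\preceq m .
\]
Given a germ $w$, put $y_1=w$ and $y_{j+1}=(\nabla-\mu_j)y_j$. Then $\yy=(y_1,\dots,y_r)$ equals $BJ^rw$, where $B$ is a unipotent triangular matrix over $H[i]$. By \eqref{eq:growth}, its entry in position $(j,k)$ is $\preceq m^{j-k}$. The same bound follows for $B^{-1}$, so $B^{\pm1}\preceq m^r$. With $\lambda_j=\mu_j+\kappa$, the equation $A(w)=f$ becomes
\begin{equation}\label{eq:system}
\delta y_j=\lambda_jy_j+y_{j+1}\quad(j<r),\qquad\quad \delta y_r=\lambda_ry_r+f .
\end{equation}
This system plays the role of the Ramis--Sibuya form in \cite{LRSV}.

We call $j$ a \emph{node} index if $\Real\lambda_j<\rho^\dagger$ for every $\rho\in W$, and a \emph{saddle} index otherwise. By \eqref{eq:dagger}, there is $\rho_*\in W$ with $\Real\lambda_j\ge\rho_*^\dagger$ for all saddle indices. We use $\tau$ as the independent variable, on a half-line $[T,\infty)$, and define
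\[
I_je(\tau)=\int_{T_j}^{\tau}\exp\Bigl(\int_s^\tau\lambda_j\Bigr)\,e(s)\,ds,
\]
where $T_j=T$ for nodes and $T_j=\infty$ for saddles. Let $\rho\in W$ satisfy $\rho\prec\rho_*$. If $T$ is large enough, depending on $\rho$, then the kernel is bounded in modulus by $\rho(\tau)/\rho(s)$ in both cases.

We call $(\rho,\theta)\in K^2$ a \emph{weight} if $\rho,\theta>0$ and
\[
\rho\prec\rho_*,\qquad \eta m^r\le\theta^r\prec1,\qquad \rho\theta^r\in W .
\]
Every $\rho\in W$ with $\rho\prec\rho_*$ is part of a weight: choose $\tilde\rho\prec\rho$ in $W$ and set $\theta^r=\max(\eta m^r,\tilde\rho/\rho)$. Let $\Hs_{\rho,\theta}$ be the Banach space of continuous maps $\yy:[T,\infty)\to\C^r$ for which the norm
\[
\max_j\ \sup_{\tau\ge T}\ \frac{|y_j|}{\rho\,\theta^{j-1}}
\]
is finite. The bound on the kernels, applied with $\rho\theta^{j-1}$, shows for large $T$ that
\begin{equation}\label{eq:kernel}
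|e|\le\rho\theta^j\quad\Rightarrow\quad|I_je|\le\rho\theta^{j-1}\int_T^\infty\theta .
\end{equation}
The last integral tends to $0$ as $T\to\infty$, by (T1).

Let $f(\tau,\yy)$ be continuous, and Lipschitz in $\yy$ with constant $O(\eta m^r)$. Consider the operator
\[
\mathcal T\yy=\bigl(I_1y_2,\dots,I_{r-1}y_r,\ I_rf(\cdot,\yy)\bigr).
\]
Since $\eta m^r\le\theta^r$, estimate \eqref{eq:kernel} shows that $\mathcal T$ is $\frac12$-Lipschitz for the norm of $\Hs_{\rho,\theta}$ when $T$ is large. If moreover $f(\tau,0)=O(\rho\theta^r)$, then $\mathcal T$ preserves the unit ball for large $T$. For this last conclusion, $f$ only needs to be defined for $|\yy|\le r\rho$.

\subsection*{Solutions with finite contact}

\begin{lemma}\label{lem:finite}
There is a solution in each deep ball $\B'\subset\B$.
\end{lemma}

\begin{proof}
Let $\varrho$ be the radius of $\B'$. Since $m$ is moderate, there is a weight with $m^r\rho\prec\varrho$. We have $P(z)=0$, so \eqref{eq:mean} gives $P(a)\preceq m|J^{r+1}(z-a)|$ whenever $J^ra\in\B$. We can therefore choose $a\in K$ with $J^r(z-a)\prec\varrho$ and $P(a)\preceq\rho\theta^r$. Define
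\[
f(\tau,\yy)=Y(J^ra+\zeta)-\nabla^ra-\cc\cdot\zeta,\qquad\text{where }\zeta=\Real(B^{-1}\yy).
\]
For $|\yy|\le r\rho$ we have $\zeta=O(m^r\rho)$, so $J^ra+\zeta\in\B'$ for large $\tau$. The function $f$ is Lipschitz in $\yy$ with constant $O(\eta m^r)$, and $f(\tau,0)=-P(a)$. Hence $\mathcal T$ has a fixed point $\yy$ in the unit ball of $\Hs_{\rho,\theta}$.

This fixed point solves \eqref{eq:system}, so $\yy=BJ^ry_1$ and $A(y_1)=f(\cdot,\yy)$. Both $f$ and the coefficients of $A$ are real. Thus $w=\Real y_1$ satisfies $J^rw=\zeta$ and $A(w)=f(\cdot,\yy)$, which means that $P(a+w)=0$.
\end{proof}

\subsection*{From finite to flat contact}

\begin{lemma}\label{lem:flat}
There is a deep ball $\B_0\subset\B$ such that, if $w$ is the difference of two solutions in $\B_0$, then $J^rw$ is flat.
\end{lemma}

\begin{proof}
Fix a weight $(\rho,\theta)$ and let $\B_0\subset\B$ be a deep ball of radius at most $\rho\theta^r/m^r$. Then $\yy=BJ^rw$ belongs to $\Hs_{\rho,\theta}$. By \eqref{eq:mean}, it solves \eqref{eq:system} with the linear function $f(\tau,\yy)=E\cdot B^{-1}\yy$, where $E$ is continuous and $|E|\le\eta$.

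Let $(\tilde\rho,\tilde\theta)$ be any weight with $\tilde\rho\preceq\rho\theta^r$. Take $T$ so large that $\mathcal T$ is a contraction of both $\Hs_{\rho,\theta}$ and its subspace $\Hs_{\tilde\rho,\tilde\theta}$. Variation of constants gives
\[
\yy=\mathcal T\yy+\mathbf h,\qquad h_j=C_j\exp\int_T^\tau\lambda_j,\quad C_j\in\C .
\]
In particular $h_j=O(\rho)$. For a saddle index the modulus of the exponential is bounded below by a multiple of $\rho_*\succ\rho$, so $C_j=0$. For a node index the exponential is flat. Thus $\mathbf h\in\Hs_{\tilde\rho,\tilde\theta}$.

The equation $\yy=\mathcal T\yy+\mathbf h$ has exactly one solution in each of the two spaces, so $\yy\in\Hs_{\tilde\rho,\tilde\theta}$. Consequently $J^rw=O(m^r\tilde\rho)$. This proves the lemma, because $\tilde\rho$ can be taken arbitrarily small in $W$ and $m$ is moderate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:existence}]
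Let $\tilde z$ be a solution in $\B_0$, and let $\B'\subset\B$ be a deep ball of radius $\varrho$. By Lemma~\ref{lem:finite}, there is a solution $y$ in a deep ball of radius $\prec\varrho$ contained in $\B_0$. By Lemma~\ref{lem:flat}, $J^r(\tilde z-y)$ is flat. Hence $J^r\tilde z(t)\in\B'$ for large $t$.
\end{proof}

\section{Proof of the main results}\label{sec:end}

\subsection{Extension by series}

\begin{proposition}\label{pro:series}
Let $K$ be admissible, with $L_{n-1}\cup\M_n\subset K\subset L_n$. Then every realization of $K$ extends to $L_n$.
\end{proposition}

\begin{proof}
By Zorn's lemma, it is enough to find a proper extension inside $L=L_n$ when $K\neq L$. Take $z\in L\setminus K$ and use the notation of Section~\ref{sec:reduction}.

Suppose first that some jet of $z$ is not generic. Then there is $r\ge1$ as in Proposition~\ref{pro:reduction}. By Section~\ref{sec:formal}, we may assume that $P(z)=0$. Let $\tilde z$ be given by Theorem~\ref{th:existence}. Both $p=J^rz$ and $\tilde p=J^r\tilde z$ lie in every deep ball, so condition (a) of Lemma~\ref{lem:extension} holds by Lemma~\ref{lem:generic}(i). Condition (b) holds because both satisfy the system
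\[
p_j'=\tau'(\kappa p_j+p_{j+1})\quad(j<r),\qquad p_r'=\tau'(\kappa p_r+Y(p)).
\]
The realization therefore extends to $K\langle J^rz\rangle$.

Suppose now that all the jets of $z$ are generic. We use the construction of Borel. Choose $a_k\in K$ with $J^k(z-a_k)\prec\rho_k$ and put $b_k=a_{k+1}-a_k$, so that $J^kb_k\prec\rho_k$. Let $\chi$ be a smooth function equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, and let $\chi_k=\chi(\tau-T_k)$. Since $\nabla(\chi_kb)=\chi_k\nabla b+(\delta\chi_k)b$, we can choose $T_k\to\infty$ such that
\[
|J^k(\chi_kb_k)|\le2^{-k}\min(\rho_1,\dots,\rho_k)\qquad\text{for }\tau\ge T_k .
\]
The sum $g=a_1+\sum_k\chi_kb_k$ is locally finite, and $|J^k(g-a_k)|\le\rho_k$ for large $t$.

By Whitney's approximation theorem \cite[Lemma 6]{Whi}, for every positive continuous function $\varepsilon$ there is an analytic $\tilde z$ with $|\tilde z^{(j)}(t)-g^{(j)}(t)|<\varepsilon(t)$ for all $j\le t$. Only countably many conditions are needed to make every $J^r(\tilde z-g)$ flat, so they all hold if $\varepsilon$ decreases fast enough. Then $J^r\tilde z$ lies in every deep ball, for each $r$. Lemmas~\ref{lem:generic}(i) and~\ref{lem:extension} apply to the families $(\nabla^jz)_{j\ge0}$ and $(\nabla^j\tilde z)_{j\ge0}$, and give the extension.
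\end{proof}

\subsection{Extension by monomials}

\begin{proof}[Proof of Theorem~\ref{th:main}]
We construct realizations of the fields $L_n$, each extending the previous one. A realization $\iota$ of $L_n$ defines a linear map $\jmath$ from $V_{n+1}$ to germs, equal to $\iota$ on $L_n^\succ$ and sending $\ell_k$ to $\log_kt$ for $k=n+1,n+2$. We require that
\begin{equation}\label{eq:exp}
\iota(e^f)=e^{\jmath f}\qquad\text{for all }f\in V_n .
\end{equation}
This implies $\iota\ell_n=\log_nt$, so the successive maps $\jmath$ extend one another. For $n=0$, we start from the realization $x\mapsto t$ of $\R\langle x\rangle$ and apply Proposition~\ref{pro:series}.

Assume that $\iota$ is defined on $L_n$. By (T1), if $f\in V_{n+1}$ is not zero, then $\jmath f$ tends to $\pm\infty$ according to the sign of $f$. We adjoin the monomials $e^f$, $f\in V_{n+1}$, one at a time and beginning with $\ell_{n+1}$. At each stage we have a realization of an admissible field $K\subset L_{n+1}$ and a subspace $V\subset V_{n+1}$ with the following properties: the field $K$ contains the monomials $e^g$ for $g\in V$, it has no other classes, and $\iota(e^g)=e^{\jmath g}$ for $g\in V$.

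Let $f\in V_{n+1}\setminus V$. For $g\in V$, both the comparison of $e^f$ with $e^g$ and that of $e^{\jmath f}$ with $e^{\jmath g}$ are decided by the sign of $f-g$. So $e^f$ and $e^{\jmath f}$ define the same cut in $K$. By o-minimality, condition (a) of Lemma~\ref{lem:extension} holds. Condition (b) holds at the first stage because $\ell_{n+1}'\in L_n$. At later stages it holds because $f'\in K$ and $\iota(f')=(\jmath f)'$. Hence $\iota$ extends to $K\langle e^f\rangle$. By the preparation theorem, this field has the required properties for the subspace $V+\R f$.

Taking unions at limit stages, we reach an admissible field that contains $L_n\cup\M_{n+1}$. Proposition~\ref{pro:series} extends its realization to $L_{n+1}$, and \eqref{eq:exp} holds for $n+1$.

In this way we obtain a realization of $\T$. Every $f\in L_n$ is the sum of an element of $L_n^\succ\subset V_{n+1}$ and a bounded element, and the exponential is definable on bounded intervals. So \eqref{eq:exp} shows that $\iota$ commutes with $\exp$, and hence with $\log$. Finally, $\Rae$ admits quantifier elimination in the language of restricted analytic functions, $\exp$ and $\log$ \cite{DMM94}. This gives property (ii) and completes the proof.
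\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:systems}]
Take $y=\iota f$. It is non-oscillating, since property (ii) applies to every definable set and to its complement. In the case of a vector field, write $\xi(\Gamma)=h\Gamma'$ with $h\neq0$. Then $y=\iota\Gamma$ tends to $0$ and satisfies $\xi(y)=(\iota h)\,y'$, where $\iota h$ and $\xi(y)$ do not vanish for large $t$. So $y$ parametrizes a trajectory of $\xi$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:borel}]
For $f\in\R[[s]]$, define a germ $\sigma f$ by $\sigma f(0)=f(0)$ and
\[
\sigma f(\pm1/t)=\iota\bigl(f(\pm1/x)\bigr)(t)\qquad\text{for large }t .
\]
The map $\sigma$ is a morphism of algebras that commutes with substitution in convergent series. It also commutes with $d/ds$ for $s\ne0$. Since $\iota$ sends infinitesimals to germs that tend to $0$, each germ $\sigma(f^{(j)})$ is continuous at the origin. Hence $\sigma f$ is of class $C^\infty$, with $(\sigma f)^{(j)}=\sigma(f^{(j)})$, and its Taylor series is $f$.
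\end{proof}

\end{document}
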